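# Depth-zero representations of groups with connected centre: reduction to unipotent representations, Langlands parameters and formal degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a reductive group with connected centre over any non-archimedean local field, split over an unramified extension. We prove that the category of depth-zero representations of $G$ is a product of categories of unipotent representations of smaller groups, compatibly with Plancherel measures. We deduce a bijection between all irreducible depth-zero representations and all tame enhanced L-parameters. It satisfies the Hiraga–Ichino–Ikeda formula for every depth-zero discrete series representation. There is no restriction on the residue characteristic or on the inner form.

## 1. Introduction

### 1.1. Previous results

Fujii [Fu] constructed a surjection from depth-zero cuspidal enhanced L-parameters onto depth-zero supercuspidal representations, for simple adjoint groups that split over an unramified extension. This extends [DR] and [FOS20]. He proved bijectivity for a list of groups, and the Hiraga–Ichino–Ikeda (HII) formula [HII] whenever bijectivity holds.

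The strongest related results that I know are the following.

* **Supercuspidal representations.** Mishra [Mi1] gives a bijection between depth-zero supercuspidal representations and cuspidal enhanced parameters for general groups. His version covering all tame supercuspidal representations assumes large residue characteristic. The depth-zero version of April 2026 is stated without that assumption.
* **Other depth-zero representations.** A bijective correspondence is known for unipotent representations [Lu95, Lu02, So], and for representations with non-singular supercuspidal support [SX]. Zhu [Zh] attaches parameters to depth-zero representations by categorical methods.
* **Hecke algebras.** Roche [Ro] reduced principal series blocks of split groups to Iwahori–Hecke algebras. Ohara [Oh] identified the *affine factor* of any depth-zero Hecke algebra with that of a unipotent type, and Mishra [Mi2] refined this. Comparing the full algebras requires the length-zero group and its 2-cocycle, which is left open in [Mi2, §1.4]. The cocycle is not trivial for all groups [AFO].
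* **Formal degrees.** Beyond supercuspidal representations, the HII formula is known for unipotent representations [FOS22], principal series of quasi-split groups [Ri], classical groups [BP] and $G_2$ [Ta].

### 1.2. Notation

Let $F$ be a non-archimedean local field with ring of integers $\mathcal O$ and residue field $k=\mathbb F_q$ of characteristic $p$. Representations are smooth and complex.

Let $G^*$ be a quasi-split connected reductive $F$-group that splits over an unramified extension. Write $X,\Phi,W$ for its cocharacter lattice, absolute root system and Weyl group, and $\sigma_0$ for the action of arithmetic Frobenius. Put $\Omega=X/\mathbb Z\Phi^\vee$. An element
$$b\in\Omega_{\sigma_0}=X^*(Z(\widehat G)^{\sigma_0})$$
defines an inner form $G=G^*_b$ [Kot]. Let $\nu=\nu_b\in X\otimes\mathbb Q$ be the average over $\langle W,\sigma_0\rangle$ of any lift of $b$.

Fix a topological generator $\iota$ of tame inertia. Put $\widehat T=\operatorname{Hom}(X,\mathbb C^\times)$ and
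$$\mathcal S=\{s\in\widehat T: w\sigma_0(s)=s^q\text{ for some }w\in W\}.$$
Elements of $\mathcal S$ have finite order prime to $p$. Deligne–Lusztig theory decomposes the depth-zero category as $\prod_{s\in\mathcal S/W}\operatorname{Rep}^s(G)$; see [La] and §3. The factor $\operatorname{Rep}^1(G)$ consists of the unipotent representations.

Call $s$ *connected* if $\widehat H=Z_{\widehat G}(s)$ is connected. Equivalently, its stabilizer $W_s$ is the Weyl group of $\Phi_s=\{\alpha\in\Phi:s(\alpha^\vee)=1\}$. There is then a unique $\sigma_s\in W\sigma_0$ that sends $s$ to $s^q$ and preserves the positive roots in $\Phi_s$. Let $H$ be the unramified quasi-split group with data $(X,\Phi_s,\sigma_s)$. Put
$$B_s=\{\beta\in (X/\mathbb Z\Phi_s^\vee)_{\sigma_s}:\ \beta\mapsto b,\ \nu_\beta=\nu\},\qquad d=\tfrac12(\dim G-\dim H).$$
The set $B_s$ is finite, and each $\beta\in B_s$ defines an inner form $H_\beta$. The split centres of $G$ and $H$ have cocharacter lattices $\Lambda=X^{W,\sigma_0}\subset\Lambda_H=X^{W_s,\sigma_s}$. Call $s$ *elliptic* if $\Lambda=\Lambda_H$.

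We say that $G$ has *connected centre* if its scheme-theoretic centre is a torus. In that case every inner form of $G^*$ is some $G_b^*$. Moreover $\widehat G_{\rm der}$ is simply connected, so every $s$ is connected by Steinberg's theorem.

On every group that splits over an unramified extension, normalize Haar measure by
$$\operatorname{vol}(G_{x,0})=q^{-(\dim G+\operatorname{rank}X)/2}\,|\mathbb G_x(k)|_{p'}.\tag{1}$$
Here $G_{x,0}\subset G(F)$ is a parahoric subgroup and $\mathbb G_x$ is its reductive quotient. Formal degrees refer to the quotient measure on $G(F)/A(F)$, where $A$ is the split centre. This is the measure of [HII] for an additive character $\psi$ of order zero; see [FOS22] or [Fu, §7].

An *enhancement* of an L-parameter $\varphi$ is an irreducible algebraic representation $\varepsilon$ of $S_\varphi=Z_{\widehat G}(\varphi)$ such that:

* $Z(\widehat G)^{\sigma_0}$ acts through $b$;
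* $\operatorname{Lie}S_\varphi$ acts through $\nu$, viewed as a character of $\operatorname{Lie}\widehat G$.

For adjoint groups $\nu=0$, and these are the representations of $\pi_0(S_\varphi)$ used in [Fu]. Let $\Phi_e(G)_s$ be the set of conjugacy classes of pairs $(\varphi,\varepsilon)$ with $\varphi$ tame and $\varphi(\iota)$ conjugate to $s$.

### 1.3. Results

**Theorem A.** *Let $s\in\mathcal S$ be connected. There is an equivalence of categories*
$$\operatorname{Rep}^s(G)\simeq\prod_{\beta\in B_s}\operatorname{Rep}^1(H_\beta).$$
*The induced bijection $\pi\mapsto\pi_H$ on irreducible representations has the following properties.*

1. *It commutes with twisting by weakly unramified characters of $G(F)$, that is, characters of $\Omega^{\sigma_0}$.*
2. *It identifies the tempered duals, and the Plancherel measure of $G(F)$ corresponds to $q^d$ times that of $H_\beta(F)$.*
3. *The representation $\pi$ is square-integrable modulo the centre if and only if $\pi_H$ is and $s$ is elliptic. In that case $\operatorname{fdeg}\pi=q^d\operatorname{fdeg}\pi_H$.*
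4. *The representation $\pi$ is supercuspidal if and only if $\pi_H$ is and $s$ is elliptic.*

**Theorem B.** *Let $s\in \mathcal S$ be connected. There is a bijection $\pi\mapsto(\varphi,\varepsilon)$ from the irreducible objects of $\operatorname{Rep}^s(G)$ to $\Phi_e(G)_s$, compatible with weakly unramified twists. Under it:*

* *$\pi$ is tempered if and only if $\varphi$ is bounded;*
* *$\pi$ is essentially square-integrable if and only if $\varphi$ is discrete;*
* *$\pi$ is supercuspidal if and only if $(\varphi,\varepsilon)$ is cuspidal.*

*If $\pi$ is square-integrable modulo the centre, then*
$$\operatorname{fdeg}\pi=\frac{\dim\varepsilon}{|\mathcal S^\natural_\varphi|}\,|\gamma(0,\varphi,\operatorname{Ad},\psi)|,\qquad \mathcal S^\natural_\varphi=\pi_0\bigl(S_\varphi\cap\widehat{G/A}\bigr).$$
*In particular, if $G$ has connected centre, we obtain such a bijection between all irreducible depth-zero representations of $G(F)$ and all classes of tame enhanced L-parameters of $G$.*

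Both theorems rest on the following extension theorem. Write $G(F)_{[y]}$ for the stabilizer of the image of a point $y$ in the reduced building.

**Theorem C.** *Suppose that $G$ has connected centre. Let $y$ be any point of its building and $\chi$ any irreducible representation of $\mathbb G_y(k)$. Then $\chi$ extends to the stabilizer in $G(F)_{[y]}$ of the orbit $\mathbb G_{y,\rm ad}(k)\cdot\chi$.*

**Corollary D.** *Fujii's map is bijective and satisfies the HII formula for every simple adjoint group that splits over an unramified extension, for every $p$.*

Corollary D removes all the exceptions in [Fu, Theorem 1.1]. The main advance over §1.1 is in Theorems A and B. They treat entire Bernstein blocks with arbitrary cuspidal support, including support that is neither unipotent nor non-singular. Equivalences like Theorem A were predicted by Dat [Da].

As in [Fu], the bijections depend on choices. I do not prove endoscopic character identities, and I do not treat ramified groups or disconnected $Z_{\widehat G}(s)$.

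### 1.4. The apartment

Let $\breve F$ be the completed maximal unramified extension of $F$. The group $\widetilde W=X\rtimes W$ acts on $V=X\otimes\mathbb R$ and permutes the affine roots $\Psi=\Phi+\mathbb Z$. Identify $\Omega$ with the stabilizer of the fundamental alcove $C$, and lift $b$ to $\omega_b\in\Omega$.

The group $G$ is obtained from $G^*$ by twisting Frobenius by a representative of $\omega_b$. It therefore has a maximal $F$-torus $T$ whose extended apartment over $\breve F$ is $V$, with Frobenius acting by
$$\sigma=t_{-\nu}\,\omega_b\,\sigma_0 .$$
The translation $t_{-\nu}$ commutes with $\widetilde W$ and $\sigma_0$. The fixed set $V^\sigma$ is an apartment of $G(F)$. Elements of $\widetilde W^\sigma$ have representatives in $N_G(T)(F)$. We write $\mathbb T$ for the reduction of $T$.

## 2. The extension theorem

### 2.1. Finite groups

We use two theorems on finite reductive groups.

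**(F1)** [Lu88] Let $\mathbb L\subset\widetilde{\mathbb L}$ be a regular embedding: the derived groups agree and $\widetilde{\mathbb L}$ has connected centre. Every irreducible representation of $\widetilde{\mathbb L}(k)$ restricts to $\mathbb L(k)$ without multiplicities. Its constituents form one $\mathbb L_{\rm ad}(k)$-orbit.

**(F2)** (Cabanes and Späth; [Sp, Theorem A], [CS24, 2.17–2.18]) Let $\mathbb L$ be absolutely simple and simply connected. Let $\mathsf E$ be the group of graph and field automorphisms of $\mathbb L(k)$ defined by a pinning. The $\mathbb L_{\rm ad}(k)$-orbits in $\operatorname{Irr}\mathbb L(k)$ have an $\mathsf E$-stable set of representatives, and each representative $\chi$ extends to $\mathbb L(k)\rtimes \mathsf E_\chi$.

**Lemma 1.** *Let $\mathbb L$ be a connected reductive $k$-group with a Borel pair over $k$. Let $\chi\in\operatorname{Irr}\mathbb L(k)$ and $O=\mathbb L_{\rm ad}(k)\cdot\chi$. The Borel pair has a $k$-pinning such that $\chi$ extends to $\mathbb L(k)\rtimes\Sigma$, where $\Sigma$ is the group of $k$-automorphisms preserving both this pinning and $O$.*

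*Proof.* The $k$-points of the adjoint maximal torus act transitively on $O$ and permute the $k$-pinnings. So it suffices to fix a pinning and show that *some* member of $O$ extends to $\mathbb L(k)\rtimes\Sigma$.

First, (F2) holds for the simply connected cover $\mathbb L_{\rm sc}$ of the derived group, with $\mathsf E$ replaced by the group of pinned $k$-automorphisms. Indeed, on a factor $\operatorname{Res}_{k'/k}\mathbb L_1$ with $\mathbb L_1$ absolutely simple, these automorphisms act on $\mathbb L_1(k')$ through graph and field automorphisms. Choose the same representatives on isomorphic pinned factors and take tensor products. This gives a stable set of representatives. After applying a pinned automorphism, we may assume that any two conjugate tensor factors of a given representative are equal. Its stabilizer is then a product of wreath products. It extends to them by letting the symmetric groups permute the tensor factors.

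Let $j:\mathbb L_{\rm sc}(k)\to\mathbb L(k)$ be the natural map. Choose a regular embedding $\widetilde{\mathbb L}$ of $\mathbb L$, and a central extension $\widetilde{\mathbb L}'\to\widetilde{\mathbb L}$ by a torus with simply connected derived group. The latter map is surjective on $k$-points, and $\mathbb L_{\rm sc}\subset\widetilde{\mathbb L}'$ is a regular embedding. By (F1), the representation $\bigoplus_{\chi'\in O}\chi'\circ j$ is multiplicity free, and its constituents form one $\mathbb L_{\rm ad}(k)$-orbit.

This orbit is $\Sigma$-stable. Its chosen representative $\chi_0$ is therefore fixed by $\Sigma$ and extends to $\mathbb L_{\rm sc}(k)\rtimes\Sigma$, say by operators $U_a$ for $a\in\Sigma$.

Exactly one $\chi'\in O$ contains $\chi_0$, and it does so once. Hence $\Sigma$ fixes $\chi'$. By Schur's lemma, there is a unique operator on $\chi'$ that implements $a$ and restricts to $U_a$ on $\chi_0$. By uniqueness these operators are multiplicative in $a$, so they extend $\chi'$. ∎

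The normalization in the last paragraph is also used for cuspidal characters in [Mi2].

### 2.2. Affine pinnings

For an affine root $a$, let $U_a\subset G(\breve F)$ be its affine root subgroup, so that $U_a/U_{a+1}\cong\bar k$. An *affine pinning* is a choice of a nonzero element of $U_a/U_{a+1}$ for each simple affine root $a$. The stabilizer of $C$ in $N_G(T)(\breve F)/T(\breve F)_{0+}$ acts on affine pinnings.

The next lemma strengthens [Fu, Theorem 5.1]. Related ideas appear in [GR] and [Ad].

**Lemma 2.** *Suppose that the centre $Z$ of $G$ is a torus, with reduction $\mathsf Z$. The stabilizer $\mathcal A$ of any affine pinning is abelian, and there is an exact sequence*
$$1\to\mathsf Z(\bar k)\to\mathcal A\to\Omega\to1 .$$

*Proof.* First consider a simple adjoint Chevalley group over $\mathbb Z$. Let $Y_\alpha$ be Chevalley root vectors, $\Delta$ the simple roots, $\theta$ the highest root and $h$ the Coxeter number. Put
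$$Y(z)=\sum_{\alpha\in\Delta}Y_\alpha+zY_{-\theta}.$$
In characteristic zero, $Y(z)$ is regular semisimple for $z\ne0$ [Kos].

The torus element on which all simple roots take the value $c$ conjugates $Y(z)$ to $c\,Y(c^{-h}z)$. So a homogeneous invariant polynomial of degree $m$ vanishes on all $Y(z)$ unless $h\mid m$, and in that case it restricts to a multiple of $z^{m/h}$. The invariants are generated in degrees at most $h$, and $Y(1)$ is not nilpotent. Hence some invariant polynomial $P$ satisfies $P(Y(z))=z$.

Now let $z$ be an indeterminate. Each $\omega\in\Omega$ has a representative $n_\omega$ over $\mathbb Z[z^{\pm1}]$ that permutes the vectors $Y_\alpha$ ($\alpha\in\Delta$) and $zY_{-\theta}$ up to signs. After multiplying by a $\mathbb Z$-point of the adjoint torus, we have $\operatorname{Ad}(n_\omega)Y(z)=Y(\pm z)$. Applying $P$ shows that the sign is $+$. Thus $n_\omega$ permutes these vectors exactly.

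Over $\overline{\mathbb Q(z)}$, all the $n_\omega$ lie in the centralizer of $Y(z)$, which is a maximal torus. So their commutators, computed in the simply connected cover, are trivial. The commutator map to the simply connected cover is defined over $\mathbb Z$. These identities therefore hold over $\mathbb Z[z^{\pm1}]$, and hence after any specialization.

Return to $G$, which is split over $\breve F$. After conjugating by $\mathbb T(\bar k)$, we may assume that the affine pinning is represented on the $i$-th simple factor by
$$x_\alpha(1)\quad(\alpha\in\Delta_i),\qquad x_{-\theta_i}(\varpi_i),$$
where $\varpi_i$ is a uniformizer of $\breve F$. Specialize $z$ to $\varpi_i$ on that factor. Let $\mathcal A'\subset G(\breve F)$ be the preimage of the subgroup of $G_{\rm ad}(\breve F)$ generated by the resulting elements $n_\omega$.

The group $\mathcal A'$ is abelian and fixes the affine pinning. Since $Z$ is a split torus over $\breve F$, the map $G(\breve F)\to G_{\rm ad}(\breve F)$ is onto, and $Z(\breve F)$ maps onto $\ker(\Omega\to\Omega_{\rm ad})$. So $\mathcal A'$ maps onto $\Omega$.

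Finally, $\ker(\mathcal A\to\Omega)$ consists of the elements of $\mathbb T(\bar k)$ killed by all roots. This is $\mathsf Z(\bar k)$, which lies in the image of $\mathcal A'$. Hence $\mathcal A$ is the image of $\mathcal A'$. ∎

### 2.3. Proofs of Theorem C and Corollary D

We may assume $y\in\overline C^{\,\sigma}$. The simple affine roots vanishing at $y$ define a Borel pair of $\mathbb G_y$. Choose a $k$-pinning for $\chi$ as in Lemma 1.

Extend it to a $\sigma$-stable affine pinning. To do so, take a root $a$ in each remaining $\sigma$-orbit, of length $m$ say, and use the $\sigma$-translates of a nonzero $\sigma^m$-fixed element of $U_a/U_{a+1}$. Let $\mathcal A$ be its stabilizer.

By Lemma 2 and Lang's theorem, $\mathcal A^\sigma\to\Omega^\sigma$ is onto with kernel $\mathsf Z(k)$. Elements of $\mathcal A^\sigma$ lift to $N_G(T)(F)$, since $H^1(\sigma,T(\breve F)_{0+})=1$.

Let $\mathcal K\subset G(F)_{[y]}$ be the stabilizer of the orbit of $\chi$. Let $\mathcal B\subset\mathcal A^\sigma$ consist of the elements represented in $\mathcal K$. The Kottwitz homomorphism identifies $G(F)_{[y]}/G_{y,0}$ with the stabilizer of $[y]$ in $\Omega^\sigma$. Therefore
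$$\mathbb G_y(k)\rtimes\mathcal B\longrightarrow\mathcal K/G_{y,0+}$$
is onto, with kernel $\{(z^{-1},z):z\in\mathsf Z(k)\}$.

By Lemma 1, $\chi$ extends to a representation $\chi'$ of this semidirect product. For $z\in\mathsf Z(k)$, the operator $\chi'(z^{-1},z)$ is a scalar. These scalars form a character of $\mathsf Z(k)$, which extends to the abelian group $\mathcal B$. Twisting $\chi'$ by the inverse of such an extension gives a representation of $\mathcal K/G_{y,0+}$ that extends $\chi$. This proves Theorem C. ∎

In particular, $\chi$ and its orbit have the same stabilizer. The quotient $G(F)_{[y]}/G_{y,0}$ is abelian. By Clifford theory, an irreducible representation of $G(F)_{[y]}/G_{y,0+}$ thus restricts to $\mathbb G_y(k)$ without multiplicities, and contains at most one member of each $\mathbb G_{y,\rm ad}(k)$-orbit. This is condition (B) of [Fu, §4], which is shown there to imply bijectivity. The HII formula follows from [Fu, Theorem 1.2]. This proves Corollary D. ∎

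## 3. Types and Jordan decomposition

This section states the known results that we need.

For a nonempty set $E\subset V$, let $\Psi_E$ be the set of affine roots vanishing on $E$, and $W_E$ the group generated by their reflections. A *flat* is a set $E=(V^{W_x})^\sigma$ with $x\in V^\sigma$. A point $x\in E$ is *generic* if $\Psi_x=\Psi_E$. All generic points have the same reductive quotient $\mathbb G_E$. The group
$$\mathcal N_E=\operatorname{Stab}_{\widetilde W^\sigma}(E)/W_E^\sigma$$
acts on $E$ and on $\operatorname{Irr}\mathbb G_E(k)$.

A *wall* $\mathfrak h$ of $E$ is a hyperplane of $E$ cut out by an affine root. Then $\mathbb G_E$ is a Levi factor of a maximal parabolic $k$-subgroup of $\mathbb G_{\mathfrak h}$. If $\rho$ is an irreducible cuspidal representation of $\mathbb G_E(k)$, its Harish-Chandra induction to $\mathbb G_{\mathfrak h}(k)$ has length at most two. Let $q_{\mathfrak h}(\rho)\geq1$ be the ratio of the dimensions of the two constituents, or $1$ if the induction is irreducible.

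### 3.1. Types

Let $x\in E$ be generic and put $J=G_{x,0}$. Let $e\in C_c^\infty(G(F))$ be the self-adjoint idempotent supported on $J$ that is attached to a unit vector of $\rho$. Then $e(1)=\dim\rho/\operatorname{vol}J$. Put
$$\mathcal H(G,\rho)=e\,C_c^\infty(G(F))\,e,$$
with its usual involution $*$ and the trace $\operatorname{tr}f=f(1)/e(1)$. This is a model of the usual Hecke algebra of $(J,\rho)$.

**(T1)** [MP, Mo99] The depth-zero category is a product of categories $\operatorname{Rep}_{E,\rho}(G)$, indexed by the $\widetilde W^\sigma$-orbits of pairs $(E,\rho)$. For any generic $x$, the functor $\pi\mapsto e\pi$ identifies $\operatorname{Rep}_{E,\rho}(G)$ with the category of $\mathcal H(G,\rho)$-modules. Its irreducible objects are supercuspidal if $\dim E=\operatorname{rank}\Lambda$, and otherwise none is.

**(T2)** [Mo93, Theorem 7.12], [AFMO, §5 and Proposition 3.9.1] Let $W(\rho)\subset\mathcal N_E$ be the stabilizer of $\rho$. The algebra $\mathcal H(G,\rho)$ has a basis $(T_w)_{w\in W(\rho)}$, with $T_w$ supported on $JwJ$.

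If $q_{\mathfrak h}(\rho)>1$, there is a unique nontrivial $r_{\mathfrak h}\in\mathcal N_E$ represented in $W_{\mathfrak h}$. It lies in $W(\rho)$ and acts as the reflection in $\mathfrak h$. These elements generate an affine reflection group $W_\rho$ that acts faithfully on $E$. We have $W(\rho)=W_\rho\rtimes\Gamma_\rho$, where $\Gamma_\rho$ is the stabilizer of the $W_\rho$-chamber containing $x$. The basis can be chosen to give an isomorphism
$$\mathcal H(G,\rho)\cong\mathcal H\bigl(W_\rho,(q_{\mathfrak h}(\rho))\bigr)\rtimes\mathbb C[\Gamma_\rho,\mu_\rho].$$
The first factor is an Iwahori–Hecke algebra and $\mu_\rho$ is a 2-cocycle.

**(T3)** [Lu95, Lu02, So] If $\rho$ is unipotent, then $W(\rho)=\mathcal N_E$ and $q_{\mathfrak h}(\rho)>1$ for every wall.

### 3.2. Jordan decomposition

For $s\in\widehat T$ put $\Psi_s=\Phi_s+\mathbb Z$, and let $W_{E,s}$ be the reflection group of $\Psi_E\cap\Psi_s$. Affine transformations act on $\widehat T$ through their linear parts.

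An element $\tau\in W_E\sigma$ defines a maximal torus $\mathbb T_\tau$ of $\mathbb G_E$. Using $\iota$, we identify the characters of $\mathbb T_\tau(k)$ with the $s\in\widehat T$ satisfying $\tau s=s^q$.

The rational Lusztig series of $\mathbb G_E(k)$ are indexed by the $W_E$-orbits of pairs $(s,c)$, where $c=W_{E,s}\tau\subset W_E\sigma$ and $\tau s=s^q$. The series consists of the constituents of the Deligne–Lusztig characters of $(\mathbb T_\tau,s)$ for $\tau\in c$. By definition, $\operatorname{Rep}^s(G)$ is the product of those $\operatorname{Rep}_{E,\rho}(G)$ for which the series of $\rho$ has first entry in $Ws$.

Let $\mathbb H_E$ be the $k$-group with cocharacter lattice $X$, roots the gradients of $\Psi_E\cap\Psi_s$, and Frobenius given by $c$. It is dual to the connected centralizer of the semisimple element of the series. The group of rational components of the full centralizer is
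$$R=\operatorname{Stab}_{W_E}(s,c)/W_{E,s}.$$

**(J1)** [Lu84, Lu88] The $\mathbb G_{E,\rm ad}(k)$-orbits in the series correspond bijectively to the $R$-orbits of unipotent representations $u$ of $\mathbb H_E(k)$. The orbit $O_u$ attached to $u$ has $|\operatorname{Stab}_R(u)|$ elements, and
$$|O_u|\dim\rho=\frac{|\mathbb G_E(k)|_{p'}}{|\mathbb H_E(k)|_{p'}}\dim u\qquad(\rho\in O_u).$$
This bijection of orbits can be chosen equivariant for the stabilizer of the series in $\mathcal N_E$. To see this, use the regular embedding $(\mathbb G_E\times\mathbb T)/Z(\mathbb G_E)$, to which the relevant automorphisms extend. Its Jordan decomposition in [DM, Theorem 7.1] commutes with automorphisms [CS13, Theorem 3.1].

**(J2)** [GM, Theorem 3.2.22] The members of $O_u$ are cuspidal if and only if $u$ is cuspidal and the centres of $\mathbb H_E$ and $\mathbb G_E$ have the same split rank. The latter condition says that $E=V^c$, the set of points fixed by every element of $c$.

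**(J3)** [Oh, §3]; see also [Lu84, Chapter 8]. Let $\rho\in O_u$ be cuspidal. Then $q_{\mathfrak h}(\rho)=q_{\mathfrak h}(u)$. The right side is computed in the group $\mathbb H_{\mathfrak h}\supset\mathbb H_E$ with roots $\Psi_{\mathfrak h}\cap\Psi_s$, and equals $1$ if $\mathbb H_{\mathfrak h}=\mathbb H_E$. By Lusztig's table of parameters it is the same for all cuspidal unipotent $u$, so the choice in (J1) does not matter.

**(J4)** [GM, Theorem 3.3.22] If the centralizer of the semisimple element of a series lies in the dual of a Levi subgroup, then Harish-Chandra induction from that Levi subgroup preserves irreducibility on the series.

## 4. Matching the types

Put $\mathfrak F=\widetilde W\sigma$, a set of affine transformations of $V$. Define $\kappa:\mathfrak F\to\Omega_{\sigma_0}$ by sending $t_{-\nu}w\sigma_0$ to the class of $w$. This map is invariant under $\widetilde W$-conjugation.

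A *triple for $G$* is a datum $(s,E,c)$ with
$$c=W_{E,s}\tau,\qquad \tau\in\mathfrak F,\qquad \tau s=s^q,\qquad\kappa(\tau)=b,\qquad E=V^c\neq\emptyset .$$
The group $\widetilde W$ acts on triples.

Call a triple *standard* if $c\subset W_E\sigma$. In that case $E\subset(V^{W_E})^\sigma\subset V^c=E$. So $E$ is a flat, and $(s,c)$ labels a series of $\mathbb G_E(k)$ satisfying the rank condition of (J2). Conversely, every such series comes from a standard triple.

**Lemma 3.** *The $\widetilde W$-orbits of triples correspond bijectively to the $\widetilde W^\sigma$-orbits of pairs consisting of a flat and a series that satisfies the rank condition. For a standard triple put*
$$N=\operatorname{Stab}_{\widetilde W}(s,E,c)/W_{E,s}.$$
*Then the stabilizer of the series in $\mathcal N_E$ is $N/R$, compatibly with the actions on $E$.*

*Proof.* Given a triple, choose $x\in E$ with $\Psi_x=\Psi_E$, and an alcove $C'$ whose closure contains $x$. Since $\tau$ fixes $x$, there is $v\in W_E$ with $v\tau C'=C'$. After conjugating we may assume $C'=C$, so that $v\tau\in\Omega\sigma$. Since $\kappa(v\tau)=b=\kappa(\sigma)$, a further conjugation by $\Omega$ gives $v\tau=\sigma$. Thus every triple is conjugate to a standard one.

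Suppose that $w\in\widetilde W$ carries one standard triple to another, with flat $E'$. Then $w\sigma w^{-1}\in W_{E'}\sigma$. Choose $v\in W_{E'}$ such that $vwC$ and $C$ lie in the same chamber of the finite reflection group $W_{E'}$. Both $\sigma$ and $(vw)\sigma(vw)^{-1}$ lie in $W_{E'}\sigma$ and preserve this chamber. They are therefore equal, so $vw\in\widetilde W^\sigma$. This proves the bijection.

When the two triples coincide, $w\mapsto vw$ defines a homomorphism $N\to\mathcal N_E$ with kernel $R$. Its image is the stabilizer of the $W_E$-orbit of $(s,c)$. ∎

From now on $s$ is connected. Its stabilizer $\widetilde W_s=X\rtimes W_s$ is then the extended affine Weyl group of $H$, and
$$\{\tau\in\mathfrak F:\tau s=s^q\}=t_{-\nu}\widetilde W_s\sigma_s .$$
Let $\tau=t_{-\nu}w\sigma_s$ belong to this set, and let $\beta$ be the class of $w$ in $(X/\mathbb Z\Phi_s^\vee)_{\sigma_s}$. Then $\beta$ maps to $\kappa(\tau)$.

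If $\tau$ has a fixed point, the average of its translation part over $\langle W_s,\sigma_s\rangle$ is zero. This says that $\nu_\beta=\nu$. Conversely, if $\nu_\beta=\nu$, the displayed set is the set $\mathfrak F$ attached to $H_\beta$. Comparing definitions gives a $\widetilde W_s$-equivariant identification
$$\{\text{triples }(s,E,c)\text{ for }G\}=\coprod_{\beta\in B_s}\{\text{triples }(1,E,c)\text{ for }H_\beta\}.\tag{2}$$

Fix a triple in (2). One conjugation makes it standard for $G$, and another makes it standard for $H_\beta$. We suppress these two conjugations from the notation.

Then $E$ is a flat for both groups, and $\mathbb H_E$ is the corresponding reductive quotient of $H_\beta$. By Lemma 3 for $H_\beta$, the group $N$ is the group $\mathcal N_E$ of $H_\beta$. By (T3), $N$ fixes every cuspidal unipotent representation $u$ of $\mathbb H_E(k)$.

By (J1) and (J2), the cuspidal members of the series thus form the disjoint union of the orbits $O_u$, for $u$ cuspidal unipotent. Each $O_u$ is stable under $N/R$, and
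$$|O_u|=|R|,\qquad |R|\,\frac{\dim\rho}{\operatorname{vol}G_{x,0}}=q^d\,\frac{\dim u}{\operatorname{vol}(H_\beta)_{x,0}}\quad(\rho\in O_u).\tag{3}$$
The second equality uses (1).

## 5. The full Hecke algebra

Keep the triple fixed. Let $D$ be a chamber of $E$ for the walls cut out by $\Psi_s$, and let $\Gamma$ be its stabilizer in $N$. By (T2) and (T3),
$$N=W_u\rtimes\Gamma,$$
where $W_u$ is generated by the reflections in these walls.

**Lemma 4.** *The group $\Gamma$ is abelian. The group $R$ is contained in $\Gamma$ and is central in $N$.*

*Proof.* Consider the homomorphism $\Gamma\to X/\mathbb Z\Phi_s^\vee$. An element of its kernel is represented in the affine Weyl group of $\Psi_s$ and stabilizes the $\Psi_s$-facet containing $D$. It therefore fixes this facet pointwise and lies in $W_{E,s}$. So the homomorphism is injective.

The group $R$ acts trivially on $E$, so $R\subset\Gamma$. The normal subgroups $R$ and $W_u$ of $N$ intersect trivially, so they commute. ∎

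We now choose the generic point. Let $V_0$ be the space of directions in $E$ on which all roots in $\Phi_s$ vanish. Then $D/V_0$ is a bounded open polytope, and $\Gamma$ fixes its barycentre. Lift the barycentre to a point $y\in D$. Choose $x\in D$ generic for $G$ and so close to $y$ that $y$ lies in the closure of the facet of $x$.

**Proposition 5.** *Let $u$ be cuspidal unipotent and $\rho\in O_u$. Then $W(\rho)=N/R$. The quotient map identifies $W_u$ with $W_\rho$ and preserves the parameters. Moreover $\Gamma_\rho=\Gamma/R$, and $\mu_\rho$ is a coboundary.*

*Proof.* **Step 1: the affine part.** Lemma 3 gives $W(\rho)\subset N/R$. By (J3) and (T3), the walls with $q_{\mathfrak h}(\rho)>1$ are exactly the walls cut out by $\Psi_s$, and their parameters are those of $u$.

The reflection in $W_u$ attached to such a wall is represented in $W_{\mathfrak h,s}\subset W_{\mathfrak h}$. So its image in $\mathcal N_E$ is $r_{\mathfrak h}$. Hence $W_u\cong W_\rho$ and $\Gamma_\rho\subset\Gamma/R$. This step is essentially Ohara's comparison [Oh].

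It remains to show that $\Gamma/R$ fixes $\rho$ and that $\mu_\rho$ is a coboundary. In Steps 2 and 3 we assume that $G$ has connected centre.

**Step 2: the stabilizer.** Let $L$ be the Levi subgroup of $G$ centralizing the split subtorus of $T$ with cocharacter space $V_0$. It has connected centre. Its roots include $\Phi_s$ and the gradients of $\Psi_E$. Consequently its reductive quotient at $x$ is $\mathbb G_E$, and all elements of $N/R$ are represented in $N_L(T)(F)$.

Representatives of $\Gamma/R$ preserve $y+V_0$, so they lie in $L(F)_{[y]}$. The group $\mathbb G_E$ is a Levi factor of a parabolic $k$-subgroup of the reductive quotient $\mathbb L_y$. Write $\operatorname{HC}$ for the corresponding Harish-Chandra induction.

Choose a regular embedding $\mathbb L_y\subset\widetilde{\mathbb L}_y$. Let $\widetilde\rho$ be an irreducible representation over $\rho$ of the corresponding Levi subgroup of $\widetilde{\mathbb L}_y$. Since $y\in D$, we have
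$$\Psi_y\cap\Psi_s=\Psi_E\cap\Psi_s .$$
The centralizer of the semisimple element of $\widetilde\rho$ in the dual of $\widetilde{\mathbb L}_y$ is connected. The displayed equality shows that it lies in the dual Levi subgroup. By (J4), $\widetilde\rho$ induces irreducibly.

Restrict this induced representation to $\mathbb L_y(k)$ and apply (F1). We find that
$$\bigoplus_{\rho'\in O_u}\operatorname{HC}(\rho')\tag{4}$$
is multiplicity free, and that its constituents form a single $\mathbb L_{y,\rm ad}(k)$-orbit.

Let $\mathcal K$ be the stabilizer of this orbit in $L(F)_{[y]}$. The group $\Gamma/R$ preserves $O_u$, and Harish-Chandra induction is independent of the parabolic subgroup. So $\mathcal K$ contains our representatives of $\Gamma/R$.

Choose a constituent $\chi$ of $\operatorname{HC}(\rho)$. By Theorem C for $L$, it extends to $\mathcal K$. In particular $\chi$ occurs in $\operatorname{HC}(\gamma\rho)$ for every $\gamma\in\Gamma/R$. As (4) is multiplicity free, $\gamma\rho=\rho$. Thus $\Gamma_\rho=\Gamma/R$.

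**Step 3: the cocycle.** We use a constituent of multiplicity one, as Lusztig [Lu84] and Geck [Ge] do for finite groups.

The group $J=G_{x,0}$ has an Iwahori decomposition with respect to any parabolic subgroup with Levi factor $L$. Its Levi part is $L_{x,0}$, and its two unipotent parts lie in $G_{x,0+}\subset\ker\rho$. The whole algebra $\mathcal H(G,\rho)$ is supported on $JL(F)J$. Under these conditions, [BK, Theorem 7.2(ii)] gives a support-preserving algebra isomorphism
$$\mathcal H(L,\rho)\cong\mathcal H(G,\rho).$$
Under it, the elements $T_\gamma$ with $\gamma\in\Gamma/R$ correspond to functions supported in $\mathcal K$.

By Frobenius reciprocity and (4), $\rho$ occurs exactly once in $\chi|_{L_{x,0}}$. The extension of $\chi$ to $\mathcal K$ therefore gives a one-dimensional module for the subalgebra of $\mathcal H(L,\rho)$ supported in $\mathcal K$. Hence $\mathbb C[\Gamma_\rho,\mu_\rho]$ has a one-dimensional module, and $\mu_\rho$ is a coboundary.

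**Step 4: arbitrary centre.** Embed $G$ in $G'=(G\times T)/Z(G)$, which has connected centre and splits over $\breve F$. We use primes for objects attached to $G'$.

Choose $\rho'\in\operatorname{Irr}\mathbb G'_x(k)$ over $\rho$. It is cuspidal, and its series has a label $(s',c)$ where $s'$ extends $s$. The coroots are unchanged, so $\Phi_{s'}=\Phi_s$. Since $s$ is connected, it follows that $W_{s'}=W_s$. Hence $R'=R$ and $\Gamma\subset\Gamma'$. The points $x$ and $y$ also serve for $G'$.

A regular embedding of $\mathbb G_x'$ is also one of $\mathbb G_x$. By (F1) and (3), an irreducible representation of it lying over $\rho'$ has $|R|$ constituents on each of these two subgroups. So $\rho'$ restricts irreducibly to $\rho$. By Step 2 for $G'$, the group $\Gamma/R$ fixes $\rho'$, and hence $\rho$.

Since $\Omega\to\Omega'$ is injective, $J'\cap G(F)=J$. View the Hecke algebras as algebras of operator-valued functions, with convolution normalized so that $J$ and $J'$ have volume one. Restriction to $G(F)$ then embeds the subalgebra of $\mathcal H(G',\rho')$ supported on $G(F)J'$ into $\mathcal H(G,\rho)$, preserving supports. So the class of $\mu_\rho$ is the restriction of the class of $\mu_{\rho'}$, which is trivial by Step 3. ∎

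Applied to $H_\beta$ with $s=1$, Proposition 5 also recovers the known triviality of the class of $\mu_u$.

## 6. Proof of Theorem A

**Normalization.** In $\mathcal H(G,\rho)$ and in $\mathcal H(H_\beta,u)$, choose the length-zero basis elements $T_\gamma$ multiplicatively. Then $T_\gamma^*T_\gamma$ is a positive scalar that depends multiplicatively on $\gamma$. After rescaling, all $T_\gamma$ are unitary.

For a simple reflection $r=r_{\mathfrak h}$, the element $T_r^*$ is a multiple of $T_r$ and satisfies the same relation $(T-q_{\mathfrak h})(T+1)=0$. Since $q_{\mathfrak h}>1$, this forces $T_r^*=T_r$. So in both algebras
$$T_w^*=T_{w^{-1}},\qquad\operatorname{tr}T_w=\delta_{w,1}.$$

**The equivalence.** By (3) and Lemma 4, we can choose a bijection $\rho\mapsto\eta_\rho$ from $O_u$ to the characters of $R$. Extend each $\eta_\rho$ to a unitary character of the abelian group $\Gamma$. Write $\bar\gamma$ for the image of $\gamma$ in $\Gamma/R$. By Proposition 5 there is a homomorphism of $*$-algebras
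$$\mathcal H(H_\beta,u)\longrightarrow\bigoplus_{\rho\in O_u}\mathcal H(G,\rho),\qquad T_{v\gamma}\longmapsto\bigl(\eta_\rho(\gamma)\,T_{v\bar\gamma}\bigr)_\rho,\tag{5}$$
where $v\in W_u$ and $\gamma\in\Gamma$.

The subalgebra $\mathbb C[R]$ is central. Let $\epsilon_\rho\in\mathbb C[R]$ be the idempotent of $\eta_\rho|_R$. The summand $\epsilon_\rho\mathcal H(H_\beta,u)$ has basis $\epsilon_\rho T_{v\gamma}$, with $\gamma$ running over representatives of $\Gamma/R$. It maps isomorphically onto the summand $\mathcal H(G,\rho)$. So (5) is an isomorphism. By orthogonality of the characters of $R$, it identifies the traces as
$$\operatorname{tr}_u=|R|^{-1}\sum_{\rho\in O_u}\operatorname{tr}_\rho.\tag{6}$$

By (T1), (T3), Lemma 3 and (2), the factors of $\prod_\beta\operatorname{Rep}^1(H_\beta)$ are indexed by an orbit of triples together with a cuspidal unipotent $u$. The factors of $\operatorname{Rep}^s(G)$ are indexed by the same data together with an element $\rho\in O_u$. Distinct $\rho$ give distinct factors, because the stabilizer $N/R$ of the series fixes each $\rho$. Thus the isomorphisms (5) give the required equivalence.

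**Property 1.** Twisting by a weakly unramified character multiplies the action of $T_w$ by the value of that character at the image of $w$ in $\Omega^{\sigma_0}$. The map $N\to\Omega^{\sigma_0}$ factors through $N/R$. So (5) commutes with these twists.

**Property 2.** By [BHK], the functor $\pi\mapsto e\pi$ identifies the tempered irreducible representations with $e\pi\neq0$ with the support of the Plancherel measure of the Hilbert algebra $(\mathcal H(G,\rho),*,\operatorname{tr})$. The Plancherel measure of the group is $e(1)$ times that of the algebra.

Write $e_G,e_H$ for the idempotents of the two types. By (5) and (6), the tempered duals correspond, and the ratio of the Plancherel measures is $|R|\,e_G(1)/e_H(1)$. By (3) this equals $q^d$.

**Property 3.** We may assume that $\pi$ and $\pi_H$ are tempered. Their Hecke modules are then identified as Hilbert spaces. Let $m\in e_G\pi$ be a unit vector.

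The function $g\mapsto\overline{\langle\pi(g)m,m\rangle}$ is invariant under convolution by $e_G$ on both sides. So it is supported on the double cosets $JwJ$ with $w\in W(\rho)$, and on each it is a multiple of $T_w$. Since $\|T_w\|_{L^2}^2=e_G(1)\operatorname{tr}(T_w^*T_w)$, we obtain
$$\int_{G(F)/A(F)}|\langle\pi(g)m,m\rangle|^2\,dg=\frac1{e_G(1)\operatorname{vol}A(\mathcal O)}\sum_{w\in W(\rho)/\Lambda}\frac{|\langle T_wm,m\rangle|^2}{\operatorname{tr}(T_w^*T_w)}.\tag{7}$$
The integral is finite exactly when $\pi$ is square-integrable modulo the centre, and it then equals $1/\operatorname{fdeg}\pi$.

The same formula holds for $\pi_H$, with a sum over $N/\Lambda_H$. By (5), its summand at $w\in N$ equals the summand of (7) at the image of $w$ in $N/R$.

In particular, the summand of (7) equals $1$ on $\Lambda_H$, which embeds in $N/R$. If $s$ is not elliptic, then $\Lambda_H/\Lambda$ is infinite and (7) diverges. If $s$ is elliptic, the split centres agree, and the sum for $\pi_H$ is $|R|$ times the sum for $\pi$. The two sums converge together, and in that case
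$$\frac{\operatorname{fdeg}\pi}{\operatorname{fdeg}\pi_H}=\frac{|R|\,e_G(1)}{e_H(1)}=q^d .$$

**Property 4.** This follows from (T1) and the inequalities $\operatorname{rank}\Lambda\le\operatorname{rank}\Lambda_H\le\dim E$. ∎

## 7. Proof of Theorem B

### 7.1. The unipotent case

We use the following result.

**(U)** [So, Theorem 1], [FOS22] Theorem B holds for $s=1$, for every connected reductive group that splits over an unramified extension.

These papers use Arthur's form of enhancements, so we explain the translation for $H_\beta$. Let $\varphi_H$ be an unramified parameter. Put $S=S_{\varphi_H}$ and $Z=Z(\widehat H)$, and let $S^{\rm sc}\subset\widehat H_{\rm sc}$ be the preimage of $SZ/Z$. Extend $\beta$ from $S\cap Z=Z^{\sigma_s}$ to an algebraic character $\tilde\beta$ of $Z$. Its pullback $\zeta$ to $Z(\widehat H_{\rm sc})$ extends the Kottwitz character of the inner form $H_\beta$.

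An enhancement in our sense extends uniquely to $SZ$ with $Z$ acting by $\tilde\beta$. We have
$$SZ=(S^{\rm sc}\times Z)/Z(\widehat H_{\rm sc}),\qquad \operatorname{Lie}S=\operatorname{Lie}Z^{\sigma_s}\oplus\operatorname{Lie}S^{\rm sc}.$$
So pullback to $S^{\rm sc}$ gives a dimension-preserving bijection from our enhancements to the irreducible representations of $\pi_0(S^{\rm sc})$ on which $Z(\widehat H_{\rm sc})$ acts by $\zeta$. These are the enhancements of [So].

The choice of the extension $\zeta$ is immaterial. Changing it twists enhancements by a character that factors through the homomorphism $S^{\rm sc}\to Z(\widehat H_{\rm sc})$ given by the commutator with the image of Frobenius.

### 7.2. Matching parameters

We use the finite form $\widehat G\rtimes\langle\sigma_0\rangle$ of the L-group. Choose $n\in\widehat G\sigma_0$ that normalizes $\widehat T$ and acts on it by $\sigma_s$. Then $nsn^{-1}=s^q$, so $n$ normalizes $\widehat H$. After multiplying $n$ by an element of $\widehat T$, we may assume that it preserves a pinning of $\widehat H$.

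Some power of $n$ then lies in the divisible group $(Z(\widehat H)^{\sigma_s})^\circ$. Multiplying $n$ by an element of that group, we may assume that $n$ has finite order.

Fix a Frobenius lift $\operatorname{Fr}$. A tame parameter with $\varphi(\iota)=s$ satisfies $\varphi(\mathrm{SL}_2)\subset\widehat H$ and $\varphi(\operatorname{Fr})=hn$ with $h\in\widehat H$. Define an unramified parameter of $H$ by
$$\varphi_H(\operatorname{Fr})=h\sigma_s,\qquad\varphi_H|_{\mathrm{SL}_2}=\varphi|_{\mathrm{SL}_2}.$$
This gives a bijection from the $\widehat G$-classes of tame parameters with inertial class $s$ to the $\widehat H$-classes of unramified parameters. It respects semisimplicity and boundedness, because $n$ has finite order. It commutes with twisting by $Z(\widehat G)$. Moreover
$$S_\varphi=S_{\varphi_H},\qquad Z_{\widehat G}(\varphi(W_F))=Z_{\widehat H}(\varphi_H(W_F)).\tag{8}$$

Let $\varepsilon$ be an enhancement of $\varphi$ for $G$. The central subgroup $Z(\widehat H)^{\sigma_s}$ acts on it by a character $\beta$ that restricts to $b$. The differential of $\beta$ is the restriction of $\nu$. Both $\nu$ and $\nu_\beta$ are invariant under $\langle W_s,\sigma_s\rangle$, so $\nu_\beta=\nu$. Thus $\beta\in B_s$, and $\varepsilon$ is an enhancement for $H_\beta$. The converse is immediate from the definitions. We obtain
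$$\Phi_e(G)_s\cong\coprod_{\beta\in B_s}\Phi_e(H_\beta)_1.\tag{9}$$

By (8), $\varphi$ is discrete if and only if $\varphi_H$ is discrete and $s$ is elliptic.

For a discrete parameter, cuspidality [AMS, Definition 6.9] depends only on the pullback of $\varepsilon$ to the centralizer of $\varphi(\mathrm{SL}_2)$ in the simply connected cover of the derived group of $Z_{\widehat G}(\varphi(W_F))^\circ$. By (8) these data are the same for $\varphi$ and $\varphi_H$. So $(\varphi,\varepsilon)$ is cuspidal if and only if $(\varphi_H,\varepsilon)$ is cuspidal and $s$ is elliptic.

### 7.3. Conclusion

Compose the bijections of Theorem A, (U) and (9). The assertions about twists, temperedness and supercuspidality follow directly.

The assertion about essential square-integrability follows from properties 1 and 3 of Theorem A. Here we use that, for elliptic $s$, every positive unramified character of $H_\beta(F)$ comes from one of $G(F)$.

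Finally, let $\pi$ be square-integrable modulo the centre. Then $s$ is elliptic and $\varphi$ is bounded. Since $\Lambda=\Lambda_H$, we have $\widehat{H/A}=\widehat H\cap\widehat{G/A}$. So (8) gives $\mathcal S_\varphi^\natural=\mathcal S_{\varphi_H}^\natural$.

We compare $\gamma$-factors as in [Fu, §7]. The adjoint representation of $\varphi$ is the direct sum of that of $\varphi_H$ and $\operatorname{Lie}\widehat G/\operatorname{Lie}\widehat H$. The second summand is tame and has no inertia invariants. Its L-factor and that of its dual are therefore $1$, and its Artin conductor equals its dimension $2d$. Since $\varphi$ is bounded, its epsilon factor has absolute value $1$ at $1/2$, and hence $q^d$ at $0$. Thus
$$|\gamma(0,\varphi,\operatorname{Ad},\psi)|=q^d\,|\gamma(0,\varphi_H,\operatorname{Ad},\psi)|.$$
Together with $\operatorname{fdeg}\pi=q^d\operatorname{fdeg}\pi_H$ and (U), this proves the HII formula for $\pi$. ∎
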